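# Cuspidal theta representations exist in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cuspidal theta representations of metaplectic covers of $GL_r$ were known to exist for $r\le 3$. We construct them in every rank. To each Hecke character $\chi$ we attach an explicit divisor $r(\chi)$ of the covering degree $n$. A square-integrable theta representation attached to $\chi$ exists exactly when $r(\chi)\mid r$, and it is cuspidal when $r=r(\chi)$. If $r=r(\chi)=n$, it is unique and has a unique Whittaker model at every place. This solves the existence problem of Friedberg and Ginzburg.

## 1. Introduction

Let $n\ge2$ and let $F$ be a number field containing the group $\mu_n$ of all $n$-th roots of unity. We assume that $F$ is totally imaginary, which is automatic for $n\geq 3$. Let $G=GL_r$ with $r\ge2$, and let $B=TN$ be the upper triangular Borel subgroup. Let $\tilde G(\mathbb A)$ be an $n$-fold Kazhdan–Patterson cover [KP1], with any twisting parameter $c$.

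Let $A\cong\mathbb R_{>0}$ be the group of positive scalars, embedded diagonally at the archimedean places. Write $L^2=L^2_{\rm disc}\oplus L^2_{\rm cont}$ for the space of genuine square-integrable functions on $AG(F)\backslash\tilde G(\mathbb A)$.

Let $\chi$ be a Hecke character of $F$. After twisting by a power of $|\cdot|$, we assume that $\chi$ is unitary and trivial on $\mathbb R_{>0}$.

**Definition.** An irreducible genuine representation of $\tilde G(F_v)$ is *theta for $\chi_v$* if it is spherical and embeds in an unnormalized induction $\mathrm{Ind}_{\tilde B}^{\tilde G}\tau$, where $\tau$ is irreducible and
$$\tau(\mathbf s(t^n))=\chi_v(\det t)\,\delta_B(t)^{(n-1)/2}\qquad(t\in T(F_v)).$$
Here $\mathbf s$ is the standard section. An automorphic representation is a *theta representation attached to $\chi$* if almost all its components are theta for $\chi_v$.

This is the definition of [FG], where the letters $n$ and $r$ are interchanged. By weak approximation, $\mathbf s(z^n)$ acts on a theta representation by $\chi(z)^r$ for every scalar idele $z$. So cuspidal theta representations lie in $L^2_{\rm disc}$.

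### Previous results

- If $\chi$ is an $n$-th power, Kazhdan and Patterson [KP1] constructed theta representations as residues of Eisenstein series. These are never cuspidal.
- Cuspidal ones were constructed by Gelbart and Piatetski-Shapiro [GPS] for $n=r=2$, by Flicker [Fl] for $r=2$, and by Patterson and Piatetski-Shapiro [PPS] for $n=r=3$. Wang's thesis [Wg] studies the extension of the last method to $n=r=4$.
- Flicker and Kazhdan [FK], following [KP2], compared trace formulas for $\tilde G$ and $G$. Their global correspondence requires local conditions that permit a simple trace formula.
- Friedberg and Ginzburg [FG] record that no cuspidal examples are known for $r\ge4$. They pose the problem of deciding for which $n,r,\chi$ one exists. For $c=0$ they prove necessary conditions [FG, Theorem 1]: *given $n$ and $\chi$, at most one $r\geq 2$ carries a cuspidal theta representation; this $r$ divides $n$; and there is no such $r$ if $\chi$ is an $n$-th power.* They leave existence open.

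### New results

For finite $v$, let $r_v$ be the order of $\chi_v|_{\mu_n}$. For complex $v$, put $r_v=1$ if $\chi_v|_{\mu_n}$ is trivial and $r_v=n$ otherwise. Define
$$r(\chi)=\operatorname{lcm}_v r_v .$$

**Theorem A.**

1. $L^2_{\rm disc}$ contains a theta representation attached to $\chi$ if and only if $r(\chi)$ divides $r$.
2. If $r=r(\chi)$, every such representation is cuspidal.
3. If $r=r(\chi)=n$, there is exactly one such representation. It has multiplicity one, and each of its local components has a one-dimensional space of Whittaker functionals.

**Corollary B.** Let $c=0$. A cuspidal theta representation attached to $\chi$ exists on the $n$-fold cover of $GL_r$ if and only if $r=r(\chi)$. Every divisor $r\ge2$ of $n$ occurs for some $\chi$.

*Proof.* Since $\mu_n\subset F$, the $n$-torsion of the idele class group is the compact group $(\prod_v\mu_n)/\mu_n$. Hence $r(\chi)=1$ exactly when $\chi$ is an $n$-th power. The first assertion now follows from Theorem A and the quoted theorem of [FG].

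For the second, take a character of $\mu_n$ of order $r$ at one finite place and its inverse at another. Extend the resulting character of $(\prod_v\mu_n)/\mu_n$ to the idele class group. ∎

Only the "only if" part of Corollary B uses [FG].

For example, take $F=\mathbb Q(i)$, $n=4$, and the unitary Hecke character $\chi$ of the curve $y^2=x^3-x$. We obtain a cuspidal theta representation of the fourfold cover of $GL_4$. We also have $r(\chi^2)=4$, although $\chi^2$ has order two modulo fourth powers.

The case $r=n$ of Theorem A(1) gives, for every $\chi$, the representation whose existence Suzuki's conjecture predicts for $GL_1$ (see [Su] and [Gi, Conjecture 1]). When $n$ is prime and $\chi$ is not an $n$-th power, it is cuspidal and hence generic, as conjectured.

### Method

Our setup has a parallel in Weissman's work [We]. There, a cover is governed by isogenies $T_{Q,n}\to T$ onto its maximal tori, and characters should be compared on the union of their images, the *regular core*. The cover then differs from a linear group by two twists, one made of quadratic Hilbert symbols and one of $n$-th roots.

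For elements whose determinant is an $n$-th power, the regular core consists of the regular $n$-th powers $y^n$. We compare trace formulas along $y\mapsto y^n$. The counterpart of the first twist is a sign that disappears globally by Hilbert reciprocity (§3). The counterpart of the second is the obstruction to extracting an $n$-th root of $\chi$, which $r(\chi)$ measures.

The main new tool is a limit form of the trace formula (§5), based on a sharp bound for certain Hecke operators (§4). It isolates the theta representations without a supercuspidal component, and it needs the fundamental lemma only for the unit element. It gives an exact character formula (Theorem C in §6), from which Theorem A follows.

Several ingredients are borrowed. A signed $n$-th power map, the reduction to twisted orbital integrals, and the use of regular Iwahori functions come from [KP2, FK]. Restricting conjugacy classes by the product formula is in the spirit of Flicker's regular trace formula. The rank one computation in §4 is familiar from Savin's work on Iwahori–Hecke algebras of covers.

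## 2. Notation and quoted results

Fix an embedding $\epsilon:\mu_n\to\mathbb C^\times$. Genuine representations transform by $\epsilon$. Test functions are smooth, compactly supported, and transform by $\epsilon^{-1}$. They act by integration over the linear group.

A superscript $\flat$ marks the analogous object for the linear group, that is, for $n=1$. Put $\rho=(\frac{r-1}2,\dots,\frac{1-r}2)$ and $K_v=G(\mathcal O_v)$, of volume one. We write $e_J$ for the idempotent of a compact open subgroup $J$ lifted to the cover.

### The cover

We use the following facts from [KP1, §0]. Here $(\cdot,\cdot)$ is the $n$-th Hilbert symbol.

**(P1)** If $E\subset M_r(F_v)$ is an étale algebra of degree $r$, the commutator of lifts of $x,y\in E^\times$ is
$$(\det x,\det y)^{1+2c}\,(x,y)_E^{-1}.$$

**(P2)** The section $\mathbf s$ over $T(F_v)$ has cocycle
$$\sigma(t,t')=(\det t,\det t')^c\prod_{i<j}(t_i,t'_j).$$

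**(P3)** Root subgroups have canonical lifts $x_\alpha$. Put $w_\alpha(z)=x_\alpha(z)x_{-\alpha}(-z^{-1})x_\alpha(z)$ and $h_\alpha(z)=w_\alpha(z)w_\alpha(1)^{-1}$. Then $h_\alpha(z)h_\alpha(z')=(z,z')^{\pm1}h_\alpha(zz')$.

**(P4)** The cover splits over $G(F)$, at complex places, and over $K_v$ for finite $v\nmid n$. We call the last splitting $\kappa$, and regard these groups as subgroups of the cover.

By (P2), for any lift $\tilde t$ of $t\in T(F_v)$,
$$\mathbf s(t^n)=\sigma(t,t)^{n(n-1)/2}\,\tilde t^{\,n}.\tag{2.1}$$
The map $t\mapsto\mathbf s(t^n)$ is a homomorphism. It equals $\kappa(t^n)$ on $T(\mathcal O_v)$ for $v\nmid n$. By reciprocity, its adelic version maps $T(F)$ into $G(F)$.

We also use the basic theory of Jacquet modules, which holds for covers [KP1, §I.2], and the fact that spherical vectors in an irreducible representation are unique up to scalars [We, §7].

### Orbital integrals

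For a regular semisimple $\gamma$ with eigenvalues $\gamma_i$, put $D(\gamma)=\prod_{i\ne j}(1-\gamma_i/\gamma_j)$ and $\Delta(\gamma)=|D(\gamma)|_v^{1/2}$. If a lift $\tilde\gamma$ commutes with the preimage of the centralizer $G_\gamma$, put
$$\Phi(\tilde\gamma,f)=\Delta(\gamma)\int_{G_\gamma\backslash G(F_v)}f(g^{-1}\tilde\gamma g)\,dg .$$
We use the same measures for the cover and for the linear group. At finite places, maximal compact subgroups of tori have volume one.

### Analytic inputs

**(Q1) The fundamental lemma for automorphic induction** ([Wa]; see also [HH]). Let $L/k$ be an unramified extension of $p$-adic fields of degree $m$, with Frobenius $\varsigma$. Let $\eta$ be an unramified character of $k^\times$ of order $m$. Let $V$ be an $L$-vector space with $\dim_kV<p$. Put $G'=GL_k(V)\supset H=GL_L(V)$, and let $K',K_H$ be the stabilizers of an $\mathcal O_L$-lattice, of volume one. If $\gamma\in K_H$ is regular in $G'$ and has characteristic polynomial $P$ over $L$, then
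$$\Delta_{G'}(\gamma)\int_{G'_\gamma\backslash G'}1_{K'}(g^{-1}\gamma g)\,\eta(\det g)\,dg=\eta(\varpi)^{\ell}\,\Phi^H(\gamma,1_{K_H}),$$
where $\ell=\sum_{0\le i<j<m}\operatorname{val}\operatorname{Res}(\varsigma^iP,\varsigma^jP)$ and $\operatorname{Res}$ is the resultant.

**(Q2) Spectral decomposition** [MW, VI.2]. The space $L^2_{\rm cont}$ is a sum of direct integrals of representations unitarily induced from proper Levi subgroups.

**(Q3) The trace class theorem** [Mü, Ji]. Test functions act on $L^2_{\rm disc}$ by trace class operators.

The cited theorem covers all arithmetic subgroups, congruence or not. It applies here because the cover splits at infinity. At each finite level, $L^2$ therefore embeds in a finite sum of spaces $L^2(A\Gamma\backslash G(F_\infty))$ with $\Gamma$ arithmetic.

**(Q4) Boundedness** [HC]. For a test function $f$ on $G(F_v)$, the function $\Phi(\cdot,f)$ is bounded. At complex places this follows from parabolic descent.

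**(Q5) Whittaker dimension.** Let $v$ be finite and let $K(m)$ be the principal congruence subgroup, lifted to the cover for large $m$. Put $d_m=|B(F_v)\backslash G(F_v)/K(m)|$. For every irreducible genuine $\pi_v$,
$$\lim_{m\to\infty}d_m^{-1}\dim\pi_v^{K(m)}=\dim\mathrm{Wh}(\pi_v).$$
Indeed, the limit is the regular coefficient in the local character expansion [Li]. That coefficient is the Whittaker dimension by [Pa].

## 3. The $n$-th power map

Call $y\in G(F_v)$ *$n$-regular* if $y^n$ has distinct eigenvalues. Then $E=F_v[y]=F_v[y^n]$. The map $y\mapsto y^n$, from $n$-regular elements to regular semisimple elements, is a proper local homeomorphism.

Let $E^{(2)}$ be the étale algebra corresponding to the Galois set of unordered pairs of distinct eigenvalues $\{y_i,y_j\}$. For odd $n$ put $u(y)=1$. For even $n$ put
$$u(y)=(\det y,-1)_2^{\,c}\;(y_i+y_j,\,-y_iy_j)_{2,E^{(2)}},$$
where $(\cdot,\cdot)_2$ is the quadratic Hilbert symbol. For any lift $\tilde y$, define
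$$y^*=u(y)\,\tilde y^{\,n}.$$
The map $y\mapsto y^*$ is continuous and commutes with conjugation. The element $y^*$ commutes with the preimage of $E^\times$.

**Lemma 1.**

1. If $t$ is diagonal, then $t^*=\mathbf s(t^n)$.
2. If $\zeta\in\mu_n$ is a scalar matrix, then $(\zeta y)^*=y^*$.
3. If $y\in G(F)$, the product over $v$ of the elements $y^*$ is the rational lift of $y^n$.

*Proof.* Part (1) follows from (2.1) and the identity $(a+b,-ab)_2=(a,b)_2$. Part (3) is Hilbert reciprocity for $F$ and $E^{(2)}$.

For odd $n$, part (2) follows from (2.1). Let $n$ be even, and put
$$\beta=(\zeta,-1)_2^{\,r(r-1)/2+rc}\,(\zeta,\det y)_2^{\,r-1}.$$
By (P1) and (2.1),
$$(\tilde\zeta\tilde y)^n=\tilde\zeta^{\,n}\tilde y^{\,n}[\tilde y,\tilde\zeta]^{n(n-1)/2}=\beta\,\tilde y^{\,n}.$$
The norm of $-y_iy_j$ from $E^{(2)}$ is $(-1)^{r(r-1)/2}(\det y)^{r-1}$. Hence $u(\zeta y)=\beta u(y)$, and the two signs cancel. ∎

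**Lemma 2.** Let $v\nmid n$ have residue characteristic $p>r$. Then $\Phi(y^*,e_K)=\Phi(y,e_K^\flat)$ for every $n$-regular $y$.

*Proof.* Write $F$ for $F_v$. Both sides vanish unless $y$ is a unit of the maximal order of $E$. After conjugation, we may assume that this order preserves $\mathcal O^r$.

Write $y=\xi y_+$, where $\xi$ has finite order prime to $p$ and $y_+$ is topologically unipotent. Put $\gamma=y^n$, so that $y^*=u(y)\kappa(\gamma)$. Let $G'$ and $H$ be the centralizers of $\xi^n$ and $\xi$.

If $g^{-1}\gamma g\in K$, the lattice $g\mathcal O^r$ is stable under $\mathcal O[\xi^n]$, which is the maximal order of $F[\xi^n]$. Hence $g\in G'K$. A topologically unipotent element has a unique topologically unipotent lift, and conjugation respects these lifts. Therefore
$$\Phi(y^*,e_K)=u(y)\,\Delta_{G'}(\gamma)\int_{E^\times\backslash G'}1_K(g^{-1}\gamma g)\,\eta'(g)\,dg,\tag{3.1}$$
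where $\eta'$ is the character given by the commutator with $\xi^n$. By (P1), $\eta'(g)$ is the product of $\epsilon\big((\xi^n,\det_kg)_k\big)^{\pm1}$ over the field factors $k$ of $F[\xi^n]$.

The same descent on the linear group gives
$$\Phi(y,e^\flat_K)=\Phi^H(y,1_{K\cap H})=\Phi^H(\gamma,1_{K\cap H}).\tag{3.2}$$
For the last equality, note that $y_+$ is a limit of powers of $y_+^n$. Thus $\mathcal O[\xi][y]=\mathcal O[\xi][\gamma]$ and $\Delta_H(y)=\Delta_H(\gamma)$.

By parabolic descent, the normalized integrals in (3.1) and (3.2) are products over the field factors of $E$. So is $u(y)$, because eigenvalues from different factors contribute $(y_i,y_j)_2=1$. We may therefore assume that $E$ is a field.

Put $k=F(\xi^n)$, $L=F(\xi)$ and $m=[L:k]$. By Kummer theory, $\eta'=\eta\circ\det_k$ with $\eta$ unramified of order $m$. By (Q1), it remains to show that $u(y)=\eta(\varpi)^\ell$.

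Put $x_i=\operatorname{val}\operatorname{Res}(P,\varsigma^iP)$. Then $x_i=x_{m-i}$ and $\ell=\frac m2\sum_{0<i<m}x_i$. Hence $\eta(\varpi)^\ell$ is $1$ for odd $m$ and $(-1)^{x_{m/2}}$ for even $m$. Since $m\mid n$, this settles odd $n$.

Let $n$ be even, so that $p$ is odd. A pair $\{i,j\}$ contributes trivially to $u(y)$ unless $\xi_j=-\xi_i$. Such pairs exist exactly when $m$ is even. For them, $-y_iy_j$ is $\xi_i^2$ times a principal unit. The projection formula gives
$$u(y)=(R,\xi^2)_{2,F(\xi^2)},\qquad R=\prod_{\xi_i=\xi,\ \xi_j=-\xi}(y_i+y_j).$$
Here $\xi^2$ is a nonsquare unit of $F(\xi^2)$, so $u(y)=(-1)^{\operatorname{val}R}$. For these pairs $\operatorname{val}(y_i+y_j)=\operatorname{val}(y_i^n-y_j^n)$. Hence $\operatorname{val}R=x_{m/2}$. ∎

## 4. Contractions that detect theta representations

In this section $v\nmid n$ is finite, with residue field of order $q$ and characteristic $p$, and $\chi_v$ is unramified. We allow $n=1$.

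Let $I\subset K$ be the standard Iwahori subgroup. Let $M$ be a standard Levi subgroup, possibly $G$, and put $I_M=I\cap M$. For an $M$-dominant $\lambda\in\mathbb Z^r$, define
$$t_\lambda=\mathbf s(\varpi^{n\lambda}),\qquad U^M_\lambda=q^{(n-1)\langle\rho_M,\lambda\rangle}\,e_{I_M}\,t_\lambda\,e_{I_M},\qquad U_\lambda=U^G_\lambda .$$
The Iwahori factorization gives $U_\lambda U_{\lambda'}=U_{\lambda+\lambda'}$ for dominant $\lambda,\lambda'$. Let $Y^+$ be the monoid generated by $\omega_i=(1^i,0^{r-i})$ for $1\le i\le r$.

**Lemma 3.** Let $V$ be a unitary genuine representation of $\tilde M$.

1. The operator $U_\lambda^M$ is injective on $V^{I_M}$ and has norm at most $1$.
2. If $M=G$ and $\lambda$ is regular, every eigenvector of $U_\lambda$ with eigenvalue of modulus $1$ is fixed by $K$.

*Proof.* Consider the alcoves in $\mathbb R^r$ cut out by the walls $\alpha+m=0$, for roots $\alpha$ of $M$ and $m\in\mathbb Z$. For an alcove $C$, let $I_C$ be generated by $T(\mathcal O)$ and the groups $x_\alpha(\varpi^m\mathcal O)$ with $\alpha+m>0$ on $C$. Thus $I_M=I_{C_0}$ for the standard alcove $C_0$.

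The cover splits uniquely over pro-$p$ subgroups. So $\kappa(T(\mathcal O))$ and the lifted pro-$p$ radical give a lift of $I_C$. These lifts agree on intersections, and the $t_\lambda$ permute them. Let $e_C$ be the corresponding orthogonal projection.

Suppose $C'$ lies on a minimal gallery from $C$ to $C''$. An affine root positive on $C'$ is positive on $C$ or on $C''$. Hence $I_{C'}\subset I_{C''}I_C$, and
$$e_{C''}e_C=e_{C''}e_{C'}e_C.\tag{4.1}$$

Now let $C,C'$ be adjacent across $\alpha+m=0$, with $\alpha+m>0$ on $C$. Let $\varphi\in e_CV$. Then $e_{C'}\varphi$ is the average of $\varphi$ over $x_{-\alpha}(\varpi^{-m}\mathcal O)$. Since $x_{-\alpha}(-z^{-1})=x_\alpha(-z)w_\alpha(z)x_\alpha(-z)$,
$$\|e_{C'}\varphi\|^2=q^{-1}\Big(\|\varphi\|^2+\sum_{b}\langle w_\alpha(b\varpi^m)\varphi,\varphi\rangle\Big),\tag{4.2}$$
where $b$ runs over representatives of $(\mathcal O/\varpi)^\times$.

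The vector $w_\alpha(b\varpi^m)\varphi$ is fixed by $x_{-\alpha}(\varpi^{-m}\mathcal O)$. So if $e_{C'}\varphi=0$, the sum in (4.2) vanishes and $\varphi=0$. Thus $e_{C'}$ is injective on $e_CV$.

By (P3),
$$w_\alpha(b\varpi^m)=(b,\varpi)^{\mp m}h_\alpha(b)w_\alpha(\varpi^m),$$
and $h_\alpha(b)\in\kappa(T(\mathcal O))$ fixes $\varphi$. If $n\nmid m$, the character $b\mapsto(b,\varpi)^m$ is nontrivial, so the sum in (4.2) vanishes. In that case $\|e_{C'}\varphi\|=q^{-1/2}\|\varphi\|$.

For each positive root $\alpha$, a minimal gallery from $C_0$ to $C_0\pm n\lambda$ crosses $n\langle\alpha,\lambda\rangle$ consecutive walls of direction $\alpha$. In total, $2(n-1)\langle\rho_M,\lambda\rangle$ of the crossed walls have $n\nmid m$. Together with (4.1), this proves (1).

For (2), an eigenvector $\varphi$ of a contraction with unimodular eigenvalue is also an eigenvector of the adjoint. So equality holds at every step of every minimal gallery from $C_0$ to $C_0-n\lambda$. For each simple root $\alpha$, one such gallery begins by crossing $\alpha=0$. Equality at that step says that $x_{-\alpha}(\mathcal O)$ fixes $\varphi$. These groups and $I$ generate $K$. ∎

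**Lemma 4.**

1. An irreducible unitary genuine $\pi$ is theta for $\chi_v$ if and only if it contains $\varphi\ne0$ with $U_\lambda\varphi=\chi_v(\det\varpi^\lambda)\varphi$ for all $\lambda\in Y^+$. Such a $\varphi$ is spherical.
2. Let $\pi$ be unitarily induced from an irreducible unitary genuine representation $\sigma$ of a proper Levi subgroup $\tilde M$. For regular dominant $\lambda$, the norm $\|\pi(U_\lambda)^k\|$ decays exponentially in $k$, uniformly in $\sigma$.

*Proof.* For an admissible representation of $\tilde M$ or $\tilde G$, consider the projection from Iwahori-fixed vectors to the $T(\mathcal O)$-fixed vectors of the unnormalized Borel Jacquet module. It is onto by Jacquet's lemma, and it carries $e\,t_\lambda e$ to $t_\lambda$. Its kernel is killed by a power of $e\,t_\lambda e$ for regular $\lambda$. By Lemma 3(1), it is therefore bijective for unitary representations.

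(1) Suppose $\varphi$ exists. It is spherical by Lemma 3(2). Its image in $\pi_N$ is a nonzero vector on which $\mathbf s(t^n)$ acts by $\chi_v(\det t)\delta_B(t)^{(n-1)/2}$. These elements are central in $\tilde T$. So the finite-dimensional module $\pi_N$ has an irreducible quotient $\tau$ on which they act in the same way. Frobenius reciprocity gives the embedding.

Conversely, suppose $\pi$ is theta. Evaluation at $1$ is nonzero on the spherical vector and transforms $U_\lambda$ into $\chi_v(\det\varpi^\lambda)$. So this joint eigenvalue occurs in the finite-dimensional space $\pi^I$.

(2) By Lemma 3(1), for $M$-dominant $\lambda'$ the eigenvalues of $t_{\lambda'}$ on the $T(\mathcal O)$-invariants of the normalized Jacquet module of $\sigma$ have modulus at most $q^{\langle\rho_M,\lambda'\rangle}$.

By the geometric lemma, each eigenvalue of $\pi(U_\lambda)$ therefore has modulus at most
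$$q^{\langle w\rho_M-\rho,\lambda\rangle},$$
for some Weyl element $w$ sending the positive roots of $M$ to positive roots. Since $\lambda$ is regular and $M\ne G$, this is at most $q^{-1/2}$.

If the Borel Jacquet module of $\sigma$ is nonzero, then $\sigma$ embeds in a principal series. Hence $\dim\pi^I$ is bounded in terms of $n$ and $r$. Triangularizing the contraction $\pi(U_\lambda)$ in an orthonormal basis gives the uniform decay. ∎

**Lemma 5.** For regular dominant $\lambda$ and $n$-regular $y$, we have $\Phi(y^*,U_\lambda)=\Phi(y,U^\flat_\lambda)$.

*Proof.* Let $t=\varpi^{\mu}$ with $\mu$ regular dominant. Consider the map
$$T(\mathcal O)\backslash I\times T(\mathcal O)\to ItI,\qquad(k,b)\mapsto k^{-1}tb\,k .$$
It is injective, with constant Jacobian $q^{2\langle\rho,\mu\rangle}=[ItI:I]$. Its image is compact and has full measure, so it is bijective.

It follows that the normalized orbital integral of $e_Ite_I$ is $q^{-\langle\rho,\mu\rangle}$ on the conjugates of $tT(\mathcal O)$, and zero elsewhere. For $\mu=n\lambda$, the same computation applies to $t_\lambda\kappa(T(\mathcal O))$ in the cover.

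Use Lemma 1(1). Both sides of the asserted identity equal $q^{-\langle\rho,\lambda\rangle}$ if $y$ is conjugate into $\varpi^\lambda T(\mathcal O)$, and both vanish otherwise. ∎

## 5. A limit trace formula

We continue to allow $n=1$. Fix a finite set $S$ of places containing:

- the archimedean places;
- the places dividing $n$ or of residue characteristic at most $r$;
- the places where $\chi$ ramifies.

We also require the ring of $S$-integers to be principal.

Let $\Sigma$ be a nonempty finite set of places outside $S$. For $\lambda=(\lambda_v)\in(Y^+)^\Sigma$ put
$$V_\lambda=\bigotimes_{v\in\Sigma}\chi_v(\det\varpi_v^{\lambda_v})^{-1}U_{\lambda_v}\ \otimes\bigotimes_{v\notin S\cup\Sigma}e_{K_v}.$$
These are commuting contractions. Let $\mathcal H_\Sigma\subset L^2_{\rm disc}$ be their common fixed space.

By Lemma 3(2), the spaces $\mathcal H_\Sigma$ decrease as $\Sigma$ grows. Let $\mathcal H$ be their intersection. By Lemma 4(1), as a representation of $\tilde G(F_S)$,
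$$\mathcal H\cong\widehat\bigoplus_\pi\pi_S,\tag{5.1}$$
where $\pi$ runs, with multiplicity, over the constituents of $L^2_{\rm disc}$ that are theta for $\chi_v$ at every $v\notin S$.

For $n=1$ we have
$$\mathcal H^\flat=\mathbb C\cdot(\chi\circ\det).\tag{5.2}$$
Indeed, if $\varphi\in\mathcal H^\flat$, then $\|e_I\varpi^\lambda\varphi\|=\|\varphi\|$, so $\varpi^\lambda\varphi=\chi_v(\det\varpi^\lambda)\varphi$. Thus $G(F_v)$ acts on $\varphi$ by $\chi_v\circ\det$ for all $v\notin S$. Weak approximation gives (5.2).

Let $\mathcal B_k$ be the box of those $\lambda$ with $\lambda_v=\sum_i m_{v,i}\omega_i$ and $k\le m_{v,i}<2k$. Let $J=(J_v)_{v\in\Sigma}$ be a family of subsets of $\{1,\dots,r\}$ of a common size $l$, with $0<l<r$. It defines a nonzero linear form
$$L_J(\lambda)=\sum_{v\in\Sigma}\log q_v\Big(r\sum_{i\in J_v}\lambda_{v,i}-l\sum_{i=1}^r\lambda_{v,i}\Big).$$
Define
$$h_k=\frac1{|\mathcal B_k|}\sum_{\substack{\lambda\in\mathcal B_k\\ |L_J(\lambda)|>\sqrt k\ \text{for all }J}}V_\lambda .$$
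The omitted $\lambda$ form a proportion $O(k^{-1/2})$ of the box.

Call $\gamma\in G(F)$ *elliptic* if $E=F[\gamma]$ is a field of degree $r$. Put $\mathrm{vol}(\gamma)=\mathrm{vol}(AE^\times\backslash\mathbb A_E^\times)$.

**Proposition 6.** For every test function $f$ on $\tilde G(F_S)$,
$$\operatorname{tr}(f\mid\mathcal H_\Sigma)=\lim_{k\to\infty}\sum_\gamma\mathrm{vol}(\gamma)\int_A\int_{\mathbb A_E^\times\backslash G(\mathbb A)}(f\otimes h_k)(a\,x^{-1}\gamma x)\,dx\,da .$$
The sum is over the elliptic conjugacy classes $\gamma$ whose rational lift commutes with the preimage of $\mathbb A_E^\times$.

*Proof.* Put $X=AG(F)\backslash G(\mathbb A)$. A test function $\phi$ acts on $L^2$ by an operator $R(\phi)$ with kernel
$$\mathcal K_\phi(x,x')=\sum_{\gamma\in G(F)}\int_A\phi(a\,x^{-1}\gamma x')\,da .$$

*Step 1: for large $k$, only elliptic $\gamma$ contribute to $\mathcal K_{f\otimes h_k}(x,x)$.*

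Suppose $\gamma$ contributes to the term $V_\lambda$. Suppose its characteristic polynomial $P$ has a monic factor $P_1\in F[X]$ of degree $l$, with $0<l<r$. Consider
$$\beta=P_1(0)^r/P(0)^l\in F^\times.$$
It is a unit outside $S\cup\Sigma$. It is homogeneous of degree zero in the eigenvalues, so $\log|\beta|_v=O_f(1)$ for $v\in S$.

At $v\in\Sigma$, the eigenvalues have valuations $n\lambda_{v,i}$, by the proof of Lemma 5. The product formula gives $L_J(\lambda)=O_f(1)$ for some $J$. This is impossible for large $k$.

*Step 2: reduction theory.*

Every point of $X$ is represented by $x=b\omega$. Here $\omega$ lies in a fixed compact set, and $b=\mathrm{diag}(b_i)$ is positive real with $\prod b_i=1$ and $b_i/b_{i+1}\gg1$. Integration over $X$ is dominated by integration against $\delta_B(b)^{-1}\,db\,d\omega$. Let $X_Y$ be the part represented with all $b_i/b_{i+1}\le e^Y$.

Fix $\phi$. If $\gamma$ contributes to $\mathcal K_\phi(x,x)$, its entries lie in a fixed fractional ideal and satisfy $|\gamma_{ij}|\ll b_i/b_j$ in every complex embedding. There are $O(\delta_B(b))$ such matrices. Hence, for $Y\geq 1$,
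$$\int_{X_Y}|\mathcal K_\phi(x,x)|\,dx\ll_\phi Y^{r-1}.\tag{5.3}$$

For $\phi=f\otimes h_k$, the fractional ideal is independent of $k$, and the bound becomes $|\gamma_{ij}|\le e^{O(k)}b_i/b_j$. For each $l$, an elliptic $\gamma$ has a nonzero entry with $i>l\ge j$. This forces $b_l/b_{l+1}\le e^{O(k)}$.

So every term of $\mathcal K_{f\otimes h_k}(x,x)$ is supported in $X_{Ck}$, for a constant $C$ and all large $k$.

*Step 3: the spectral side.*

Let $P_k$ be multiplication by the characteristic function of $X_{Ck}$. By [DM], $f$ is a finite sum $\sum_i\phi_i*\psi_i$. Then
$$R(f\otimes h_k)=\sum_iR(\phi_i\otimes V_0)\,R(h_k)\,R(\psi_i\otimes V_0).$$
Apply (5.3) to convolution squares. It shows that $P_kR(\phi_i\otimes V_0)$ and $R(\psi_i\otimes V_0)P_k$ have Hilbert–Schmidt norm $O(k^{(r-1)/2})$. Thus $P_kR(f\otimes h_k)P_k$ is of trace class. By Step 2, its trace is
$$I_k=\int_X\mathcal K_{f\otimes h_k}(x,x)\,dx .$$

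For any $v\in\Sigma$, the operator $R(h_k)$ is the product of a contraction and the $k$-th power of $U_{\omega_1+\dots+\omega_r}$ at $v$. By (Q2) and Lemma 4(2), its norm on $L^2_{\rm cont}$ decays exponentially. The Hilbert–Schmidt norms above grow only polynomially. So the contribution of $L^2_{\rm cont}$ to $I_k$ tends to zero.

On $L^2_{\rm disc}$, the mean ergodic theorem shows that $R(h_k)$ converges strongly to the orthogonal projection onto $\mathcal H_\Sigma$. Also $P_k\to1$ strongly, and $R_{\rm disc}(f\otimes V_0)$ is of trace class by (Q3). Therefore $I_k\to\operatorname{tr}(f\mid\mathcal H_\Sigma)$.

*Step 4: the geometric side.*

By Steps 1 and 2, $I_k$ unfolds absolutely into a sum over elliptic classes. The term of $\gamma$ contains the integral over $AE^\times\backslash\mathbb A_E^\times$ of the commutator with $\gamma$. This integral is $\mathrm{vol}(\gamma)$ if the commutator is trivial, and zero otherwise. ∎

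## 6. The character formula

For each place $v$, define an invariant distribution on the cover by
$$\theta_v(f)=\sum_{T'}\frac1{|W(T')|}\int_{T'}\Delta(y)\,\chi_v(\det y)\,\Phi(y^*,f)\,dy .$$
Here $T'$ runs over the conjugacy classes of maximal tori of $G(F_v)$, and $W(T')$ is the Weyl group in $G(F_v)$. The integrals converge by (Q4).

**Theorem C.** Let $f=\bigotimes_{v\in S}f_v$, where each $f_v$ is supported on elements with determinant in $F_v^{\times n}$. Then
$$\operatorname{tr}(f\mid\mathcal H)=\prod_{v\in S}\theta_v(f_v).$$

*Proof.* For a class function $\psi$ on the $n$-regular elements of $G(F_S)$, put
$$\ell_k^\chi(\psi)=\sum_y\mathrm{vol}(y)\,\Phi^S(y,h_k^\flat)\int_A\psi(ay)\,da .$$
The sum is over $n$-regular elliptic classes in $G(F)$, and $\Phi^S$ is the normalized orbital integral outside $S$.

On the linear group, the classes contributing to Proposition 6 have eigenvalues of distinct valuations at $\Sigma$. So they are $n$-regular. Since $\prod_v\Delta(y)=1$, we obtain
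$$\operatorname{tr}(g\mid\mathcal H_\Sigma^\flat)=\lim_k\ell_k^\chi(\Phi(\cdot,g))\tag{6.1}$$
for every test function $g$ on $G(F_S)$.

Now let $\gamma$ contribute to Proposition 6 on the cover. Then $\det\gamma$ is an $n$-th power at $S$ and has valuation divisible by $n$ elsewhere. So $F(\sqrt[n]{\det\gamma})$ is an abelian extension, everywhere unramified and split at $S$. By the choice of $S$ it is trivial.

By (P1), the commutation condition now says that $\gamma$ is an $n$-th power in every completion of $E$. Since $\mu_n\subset E$, we get $\gamma=y^n$ with $y\in E$. There are exactly $n$ choices of $y$, and they are pairwise nonconjugate. Conversely, every such $y^n$ satisfies the commutation condition.

Replace the sum over $\gamma$ by $1/n$ times the sum over $y$. The substitution $a\mapsto a^n$ in $A$ cancels the factor $1/n$. Lemmas 1(3), 2 and 5 then give
$$\operatorname{tr}(f\mid\mathcal H_\Sigma)=\lim_k\ell^\chi_k(\psi),\qquad\psi(y)=\Phi(y^*,f).\tag{6.2}$$

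The function $\psi$ need not be the orbital integral of a test function, so we approximate it.

First, there is a test function $g\ge0$ on $G(F_S)$ with $\Phi(\cdot,g)\ge|\psi|$. Indeed, $\psi$ is bounded by (Q4), and it is supported over a compact set of characteristic polynomials. By Weyl integration, $\Phi(\cdot,g)$ is the density of the push-forward of $g$ to the space of characteristic polynomials, up to factors bounded above and below on compact sets. The characteristic polynomial map is submersive at companion matrices. So any $g$ that is large enough near the relevant companion matrices will do.

Let $b\in C_c^\infty(F_S^\times)$ with $0\le b\le1$. Define test functions on $G(F_S)$ by
$$f_b(y)=b(D(y^n))\,\frac{\Delta(y^n)}{\Delta(y)}\,f(y^*),\qquad g_b(y)=\big(1-b(D(y^n))\big)\,g(y).$$
Then $|\psi-\Phi(\cdot,f_b)|\le\Phi(\cdot,g_b)$. The weights defining $\ell_k^\chi$ are bounded in absolute value by the nonnegative weights for the trivial character. Hence
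$$|\ell_k^\chi(\psi)-\ell^\chi_k(\Phi(\cdot,f_b))|\le\ell_k^{1}(\Phi(\cdot,g_b)).$$
Let $k\to\infty$, using (6.1) and (6.2). Then let $\Sigma$ exhaust the places outside $S$, using (Q3) and (5.2). This gives
$$\Big|\operatorname{tr}(f\mid\mathcal H)-\int f_b\cdot(\chi\circ\det)\Big|\le\int g_b .$$
By Weyl integration, the same inequality holds with $\prod_v\theta_v(f_v)$ in place of the trace. Finally, $\int g_b\to0$ as $b$ increases to $1$. ∎

## 7. Proof of Theorem A

We use the following fact twice.

$(*)$ *A set of $l$ consecutive residues modulo $n$, with $0<l<n$, is stable under no nonzero translation.*

Indeed, the set has exactly one element whose predecessor lies outside it.

### 7.1. Existence

By Theorem C, $\mathcal H\neq0$ if and only if $\theta_v\ne0$ for all $v\in S$. For the "only if" direction, use positive approximate identities. By (5.1), it suffices to prove that $\theta_v\ne0$ exactly when $r_v\mid r$.

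*Finite places.* By Lemma 1(2), the substitution $y\mapsto\zeta y$ gives $\theta_v=\chi_v(\zeta)^r\theta_v$ for $\zeta\in\mu_n$. So $\theta_v=0$ unless $r_v\mid r$.

Suppose $r_v\mid r$. Choose an $n$-regular $y_0$ generating a field of degree $r$. The $n$-th roots of $y_0^n$ are exactly the $\zeta y_0$ with $\zeta\in\mu_n$. Take a small compact open neighbourhood $\Omega$ of $y_0$. Let $f$ equal $1$ on $\Omega^*=\{y^*:y\in\Omega\}$ and vanish outside $\mu_n\Omega^*$. Then
$$\theta_v(f)=n\,\chi_v(\det y_0)\int_\Omega\frac{\Delta(y^n)}{\Delta(y)}\,dy\ne0 .$$

*Complex places.* Write $\chi_v(z)=z^\beta\bar z^{\beta'}$ and $j=\beta-\beta'\in\mathbb Z$. Thus $r_v=1$ exactly when $n\mid j$. The Weyl denominator formula gives
$$\Delta(t)\chi_v(\det t)=\sum_{w,w'\in S_r}\operatorname{sgn}(ww')\prod_it_i^{\beta+\rho_{w(i)}}\,\bar t_i^{\,\beta'+\rho_{w'(i)}} .$$
On integrating against $\Phi(t^n,f)$, only the terms trivial on $\mu_n^r$ survive. These are the pairs with
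$$j+\rho_{w(i)}-\rho_{w'(i)}\equiv0\pmod n\quad\text{for all }i.\tag{7.1}$$
Each surviving term gives a nonzero multiple of the character of a principal series with infinitesimal character
$$(\nu,\nu'),\qquad\nu_i=\frac{\beta+\rho_i}n,\quad\nu'_i=\frac{\beta'+\rho_i}n.\tag{7.2}$$

Pairs in one diagonal $S_r$-orbit give the same character with the same sign. Different orbits give linearly independent characters. So $\theta_v\ne0$ exactly when (7.1) has a solution.

A solution exists exactly when the multiset of residues of $1,\dots,r$ is stable under translation by $j$. By $(*)$, this means $n\mid j$ or $n\mid r$. This proves Theorem A(1).

We record a consequence. *At each complex place, every constituent of $\mathcal H$ has the infinitesimal character (7.2).*

Indeed, let $z$ be an element of the centre of the enveloping algebra killed by (7.2). Let $f$ be as in Theorem C. That theorem gives
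$$\operatorname{tr}\big((zf)*(zf)^*\mid\mathcal H\big)=0,$$
where the second star denotes the adjoint. So $zf$ acts by zero on $\mathcal H$. Now let $f$ run through an approximate identity.

### 7.2. Cuspidality

Let $r=r(\chi)$, and let $\pi\subset L^2_{\rm disc}$ be a theta representation attached to $\chi$. Enlarge $S$ so that $\pi\cap\mathcal H\ne0$. Take a nonzero automorphic form $\varphi$ in this intersection. It suffices to show that $\varphi$ is cuspidal.

Suppose that its constant term $\varphi_P$ is nonzero, where $P=MN_P$ is the standard parabolic of type $(l,r-l)$ and $0<l<r$. For $z\in\mathbb A^\times$, put
$$t(z)=\mathbf s(\mathrm{diag}(z^n1_l,1_{r-l})).$$
This element is central in $\tilde M(\mathbb A)$. We claim that
$$\varphi_P(t(z)g)=\chi(z)^l\,|z|^{(n-1)l(r-l)/2}\,\varphi_P(g).\tag{7.3}$$

First let $z\in F_v^\times$ with $v\notin S$. By the Iwasawa decomposition we may take $g_v\in\tilde M$. For units $z$, the claim follows from $K_v$-invariance. For $z=\varpi_v$, it follows from $U_{\omega_l}\varphi=\chi_v(\varpi_v)^l\varphi$, because $e_It_{\omega_l}\varphi$ is the average of $t_{\omega_l}\varphi$ over $N_P(\mathcal O_v)$.

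The claim also holds for $z\in F^\times$, by automorphy. Weak approximation proves it for all $z$.

Taking $z\in\mu_n\subset F_v^\times$ in (7.3) gives $r_v\mid l$ for every finite $v$. Since $r(\chi)\nmid l$, some complex place $v$ has $r_v=n$. Thus $r=n$, and $n\nmid j$ at this place.

The constant term factors through the $\mathfrak n_P$-coinvariants of $\pi_v$. By (7.3), these have an irreducible subquotient $\delta_P^{1/2}(\sigma_1\otimes\sigma_2)$ in which the scalar $z^n$ acts on $\sigma_1$ by
$$\chi_v(z)^l\,(z\bar z)^{-l(r-l)/2}.$$
The infinitesimal character of $\sigma_1$ is $((\nu_i)_{i\in J},(\nu'_i)_{i\in J'})$ for two subsets $J,J'$ of size $l$. Comparing central characters gives
$$\sum_{i\in J}\rho_i=\sum_{i\in J'}\rho_i=-\frac{l(r-l)}2 .$$
This is the smallest possible value, so $J=J'=\{r-l+1,\dots,r\}$.

Now $\sigma_1$ is a subquotient of a principal series of $GL_l(\mathbb C)$. So some permutation $w$ of $J$ satisfies $\nu_i-\nu'_{w(i)}\in\mathbb Z$ for all $i\in J$. This says that $J$ modulo $n$ is stable under translation by $j$, which contradicts $(*)$. This proves Theorem A(2).

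### 7.3. Uniqueness and Whittaker models

Let $r=r(\chi)=n$. At any place, the substitution $\gamma=t^n$ writes the split torus term of $\theta_v(f)$ as
$$\int_{T(F_v)}\Psi_v(\gamma)\,\Phi(\mathbf s(\gamma),f)\,d\gamma,\qquad\Psi_v(\gamma)=\frac{|n|_v^{-n}}{n!}\sum_{t^n=\gamma}\Delta(t)\chi_v(\det t),$$
where the integrand is supported on $n$-th powers.

At $\gamma=1$, only the $n!$ orderings of $\mu_n$ contribute. Each has $\Delta(t)=|n|_v^{n/2}$ and $\det t=(-1)^{n-1}$. Hence
$$C_v:=\Psi_v(1)=|n|_v^{-n/2}\,\chi_v(-1)^{n-1},\qquad\prod_{v\in S}C_v=1.\tag{7.4}$$

*Complex places.* The solutions of (7.1) form a single orbit. So $\theta_v=C_v\operatorname{tr}\mathcal I_v$ for one principal series $\mathcal I_v$. It is irreducible, because $\nu_i-\nu_{i'}\notin\mathbb Z$ for $i\ne i'$.

Up to the Weyl group, it is the only principal series with infinitesimal character (7.2). Hence $\pi_v\cong\mathcal I_v$ for every $\pi$ in (5.1).

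*Finite places.* We claim that
$$\lim_{m\to\infty}d_m^{-1}\,\theta_v(e_{K(m)})=C_v.\tag{7.5}$$
For large $m$, the lift of $K(m)$ sends $\exp Z$ to the $n$-th power of any lift of $\exp(Z/n)$. It therefore commutes with conjugation and agrees with $\mathbf s$ on $T\cap K(m)$. So the orbital integrals of $e_{K(m)}$ are those of $e^\flat_{K(m)}$, and their supports shrink to $1$.

On the split torus, $\int_T\Phi(\gamma,e^\flat_{K(m)})\,d\gamma=d_m$. This is a constant multiple of $q^{mr(r-1)/2}$. Scaling on the Lie algebra, together with (Q4), shows that the corresponding integral over any other torus is $O(d_m)$.

In a nonsplit torus, every solution of $y^n=1$ has a repeated eigenvalue. So there $\sum_{y^n=\gamma}\Delta(y)\to0$ as $\gamma\to1$. Only the split torus survives in the limit, which proves (7.5).

*Conclusion.* Apply Theorem C with $e_{K(m)}$ at all finite places of $S$, and cancel $\prod_{v\mid\infty}\operatorname{tr}\mathcal I_v(f_v)$. We obtain
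$$\sum_\pi\ \prod_{v\in S,\ v\nmid\infty}\dim\pi_v^{K(m)}=\prod_{v\mid\infty}C_v\prod_{v\in S,\ v\nmid\infty}\theta_v(e_{K(m)}),$$
with $\pi$ as in (5.1). Divide by the product of the $d_m$ and let $m\to\infty$. By Fatou's lemma, (Q5), (7.4) and (7.5),
$$\sum_\pi\ \prod_{v\in S,\ v\nmid\infty}\dim\mathrm{Wh}(\pi_v)\le1 .$$

The sum is nonempty by Theorem A(1). Each $\pi$ is cuspidal by Theorem A(2), hence generic by the usual Fourier expansion on $GL_r$. So every term is at least $1$.

There is therefore exactly one $\pi$, counted with multiplicity, and $\dim\mathrm{Wh}(\pi_v)=1$ at all finite $v\in S$. At complex places, uniqueness is the classical statement for $GL_n(\mathbb C)$. Since $S$ can be taken arbitrarily large, Theorem A(3) follows. ∎
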